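\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{nul}{}[section]
\newtheorem{dfn}[nul]{Definition}
\newtheorem{rmk}[nul]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[nul]{Theorem}
\newtheorem{prop}[nul]{Proposition}
\newtheorem{lem}[nul]{Lemma}
\newtheorem{cor}[nul]{Corollary}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sph}{\mathbb{S}}

\title{Greek Letter Elements at Every Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
At every prime and every height $n$, we prove that almost all members of a $v_n$-periodic Greek letter family are nonzero in the stable homotopy groups of spheres. In particular, each layer of the chromatic filtration of the stable stems is infinite. The elements are detected in the local cohomology of Lubin--Tate theory, by means of a counting argument that applies in almost all degrees. At the prime $2$, the Real orientation of Lubin--Tate theory then produces infinitely many Adams--Novikov differentials on Greek letter elements of each height.
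\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

We work locally at an arbitrary prime $p$. Call a set $Z$ of natural numbers \emph{thin} if, for some $\delta>0$, it has $O(T^{1-\delta})$ elements in $[0,T]$. Our first theorem says that Greek letter elements are essential, apart from a thin set of exceptions.

\begin{thm}\label{thm:main}
Let $V$ be a generalized Moore spectrum of type $n\geq 1$, with top cell in dimension $d$. Let $f:\Sigma^bV\to V$ induce multiplication by a positive power of $v_n$ on $BP_*V$. For all $k\geq 1$ outside a thin set, the composite
$$S^{kb}\longrightarrow \Sigma^{kb}V\xrightarrow{\ f^k\ }V\longrightarrow S^d$$
is nonzero and has Adams--Novikov filtration exactly $n$. It is nonzero in $\pi_*L_n\Sph$ and zero in $\pi_*L_{n-1}\Sph$.
\end{thm}

Hopkins and Smith \cite{HopkinsSmith} showed that such pairs $(V,f)$ exist for all $p$ and $n$. This gives:

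\begin{cor}\label{cor:layers}
For every $p$ and every $n\geq1$, the chromatic layer
$$\ker(\pi_*\Sph\to\pi_*L_{n-1}\Sph)\,/\,\ker(\pi_*\Sph\to\pi_*L_n\Sph)$$
is nonzero in a set of stems of positive lower density. The same holds for the $n$-line of the Adams--Novikov $E_\infty$-page. In particular, that page has no horizontal vanishing line.
\end{cor}

Our second theorem concerns the algebraic Greek letter elements $\alpha_k^{(n)}$, which are defined on the $n$-line of the $E_2$-page whether or not a self-map realizes them. Its proof rests on the Real orientation of Lubin--Tate theory, due to Hahn and Shi \cite{HahnShi}.

\begin{thm}\label{thm:diff}
Let $p=2$ and $n\geq1$. For all
$$k\equiv n+2+2^n(n-1)\pmod{2^{n+1}}$$
outside a thin set, the class $\alpha_k^{(n)}$ supports a nonzero Adams--Novikov differential of length at most $2^{n+1}-1$.
\end{thm}

For $n=1$ these are the classes $\alpha_{4m+3}$, on which Novikov \cite{Novikov} found $d_3$-differentials. The next two cases are $\beta_{8m}$ and $\gamma_{16m+5}$.

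\subsection{Motivation and Main Results}

Chromatic homotopy theory predicts that the stable stems are organized into periodic families, with new families appearing at each height. The basic examples come from generalized Moore spectra. One starts with $V_0=\Sph$, and takes $V_{j+1}$ to be the cofiber of a self-map of $V_j$ that induces multiplication by a positive power of $v_j$ on $BP$-homology, where $v_0=p$. The spectrum $V_n$ has type $n$, and iterating a further self-map gives the composites of Theorem~\ref{thm:main}.

The periodicity theorem guarantees that these composites can be formed, but not that any of them is nonzero. At height $1$ they lie in the image of $J$ and were studied by Adams \cite{Adams}. Smith \cite{Smith} proved the nontriviality of the $\beta$-family for $p\geq5$. Toda \cite{Toda} constructed the $\gamma$-family for $p\geq7$, and Miller, Ravenel, and Wilson \cite{MRW} introduced the chromatic spectral sequence to prove its nontriviality. Height $2$ families at the primes $3$ and $2$ were later obtained with the help of topological modular forms \cite{BP,BHHM,BMQ}.

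Each of these results depends on an explicit calculation at the height in question. For $n\geq4$, we know of no prime at which a Greek letter family had been proved nonzero in homotopy. To our knowledge it was also open whether, at a fixed prime, infinitely many layers of the chromatic filtration are nonzero. The known lower bounds on the size of the stable stems \cite{Burklund,BHLS} do not locate elements of $\pi_*\Sph$ in a given layer of large height.

Hahn and Shi \cite{HahnShi} study the stable stems at all heights at once, by mapping the sphere to the $C_2$-fixed points of the Lubin--Tate spectrum $E_n$. Their Real orientation $MU_{\mathbb R}\to E_n$ makes the target computable for every $n$. We also use $E_n$ for detection, with $\pi_*E_n$ replaced by its local cohomology $\pi_*E_n/(p^\infty,v_1^\infty,\ldots,v_{n-1}^\infty)$. Greek letter elements are plainly visible there. The difficulty is that there is no Hurewicz map from the stable stems to this module. We show that, in almost all degrees, one may argue as though there were.

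To state the outcome, we recall some notation from \cite{MRW} and \cite[Chapter~5]{RavenelGreen}. For a comodule $M$, write $\Ext^{s,t}(M)=\Ext^{s,t}_{BP_*BP}(BP_*,M)$. Starting from $N^0=BP_*$, the chromatic resolution consists of short exact sequences
\begin{equation}\label{eq:chromatic}
0\longrightarrow N^j\longrightarrow v_j^{-1}N^j\longrightarrow N^{j+1}\longrightarrow0.
\end{equation}
Their connecting maps compose to the \emph{Greek letter map}
$$\eta:\Ext^{0,t}(N^n)\longrightarrow\Ext^{n,t}(BP_*),$$
and $\alpha_k^{(n)}=\eta(v_n^k/pv_1\cdots v_{n-1})$.

We call $J=(v_0^{i_0},\ldots,v_{n-1}^{i_{n-1}})$ an \emph{admissible ideal of length $n$} if all $i_j$ are positive and each generator is invariant modulo the preceding ones. The elements of $N^n$ annihilated by $J$ form a subcomodule $N^n[J]$. It is a shifted copy of $BP_*/J$, generated by $1/v_0^{i_0}\cdots v_{n-1}^{i_{n-1}}$.

\begin{thm}\label{thm:E2}
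Let $J$ be an admissible ideal of length $n\geq1$. For all $t\geq0$ outside a thin set, every nonzero $x\in\Ext^{0,t}(N^n[J])$ has the following properties.
\begin{enumerate}
\item The class $\eta(x)$ is nonzero, and it is not a boundary on any page of the Adams--Novikov spectral sequence.
\item If $p=2$ and $t\equiv-2\pmod{2^{n+2}}$, then $\eta(x)$ supports a nonzero differential of length at most $2^{n+1}-1$.
\end{enumerate}
\end{thm}

\begin{rmk}
We do not determine the exceptional sets, nor do we show that they are finite. Whether a particular $\alpha_k^{(n)}$ is nonzero is not decided by our method.
\end{rmk}

\subsection{Summary of Contents}

Section~\ref{sec:size} shows that a fixed line of $\Ext(BP_*/p)$ has total dimension $O(T\log^CT)$ in degrees at most $T$. The proof combines the algebraic Novikov spectral sequence \cite{Novikov,Miller} with the Frobenius of the cobar complex, that is, with the algebraic Steenrod operation $P^0$. The statement is similar in spirit to the boundedness theorem of Carlisle and Wood for the hit problem \cite{CarlisleWood}.

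This estimate leaves room for very few long $v_j$-towers. On the other hand, a periodic class can vanish unexpectedly in the sphere only if such a tower begins in a corresponding degree. To compare the two facts, we need Moore objects whose self-maps have controlled degree. Section~\ref{sec:moore} constructs them among Pstr\k{a}gowski's synthetic spectra \cite{Pstragowski}, modulo a power of $\tau$. The construction is a quantitative form of the Leibniz rule argument of Hopkins and Smith \cite{HopkinsSmith}. Section~\ref{sec:count} carries out the count.

Section~\ref{sec:main} proves Theorem~\ref{thm:main}. It uses only the underlying spectrum of $E_n$, and it works at all primes. Section~\ref{sec:real} brings in the formal inverse action at $p=2$. There the Real orientation supplies a gap and a periodicity at every height, and we conclude in the manner of Hill, Hopkins, and Ravenel \cite{HHR}.

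\section{The Size of an Adams--Novikov Line}\label{sec:size}

This section is devoted to the following estimate.

\begin{thm}\label{thm:size}
For each $s\geq0$ there is a constant $C$ such that
$$\sum_{t\leq T}\dim_{\F}\Ext^{s,t}(BP_*/p)=O(T\log^CT).$$
\end{thm}

Let $P=\F[t_1,t_2,\ldots]$ and $Q=\F[q_0,q_1,\ldots]$, and put $t_0=1$. The formulas
$$\Delta(t_m)=\sum_{i=0}^m t_i\otimes t_{m-i}^{p^i},\qquad \psi(q_m)=\sum_{i=0}^m q_i\otimes t_{m-i}^{p^i}$$
make $P$ a Hopf algebra and $Q$ a comodule algebra. Let $\Omega$ be the cobar complex, with $\Omega^s=Q\otimes P^{\otimes s}$, and let $\overline\Omega=\Omega/q_0$. If the cobar complex of $BP_*/p$ is filtered by the powers of $(v_1,v_2,\ldots)$, then its associated graded is $\overline\Omega$, with $q_m$ representing $v_m$ \cite[\S\S4.3--4.4]{RavenelGreen}. This filtration is finite in each degree.

Give $q_m$ \emph{weight} $p^m$ and $t_m$ weight $p^m-1$. The differential preserves weight, and each $\Omega^s$ is finite dimensional in each weight. The weight of a monomial in $\overline\Omega$ is at most its internal degree.

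\begin{dfn}
A vector space graded by nonnegative weights is \emph{small} if its dimension in weights at most $T$ is $O(T\log^CT)$ for some $C$.
\end{dfn}

Smallness is preserved by subquotients and extensions, and by shifting or rescaling the weights. It suffices to prove that each $H^s(\overline\Omega)$ is small.

Let $\phi$ denote the $p$th power map of either $\Omega$ or $\overline\Omega$. It is an injective chain map that multiplies weights by $p$. We factor it using the maps of cosimplicial algebras
\begin{align*}
\alpha&:\overline\Omega\to\Omega,& \alpha(q_{m+1})&=q_m^p,& \alpha(t_m)&=t_m,\\
\beta&:\Omega\to\overline\Omega,& \beta(q_m)&=q_{m+1},& \beta(t_m)&=t_m^p.
\end{align*}
Both are compatible with the formulas for $\Delta$ and $\psi$, and $\alpha\beta=\phi$ and $\beta\alpha=\phi$.

Let $P'=\F[t_1^p,t_2^p,\ldots]$ and $P_1=P/(t_1^p,t_2^p,\ldots)$. For each $P$-comodule $M$ there is a Cartan--Eilenberg spectral sequence \cite[A1.3.14]{RavenelGreen}
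\begin{equation}\label{eq:CE}
H^a(P';H^b(P_1;M))\Longrightarrow H^{a+b}(P;M).
\end{equation}
The $t_m$ are primitive in $P_1$. Hence $H^*(P_1;\F)$ has, for each $m\geq1$, at most two algebra generators, and these have weight at least $p^m-1$. In particular, $H^b(P_1;\F)$ has dimension $O(\log^bT)$ in weights at most $T$.

\begin{lem}\label{lem:beta}
If $H^i(\Omega)$ is small for $i<s$, then $\beta:H^i(\Omega)\to H^i(\overline\Omega)$ has small kernel and cokernel for $i\leq s$.
\end{lem}

\begin{proof}
Take $M=Q/q_0$ in \eqref{eq:CE}. Its coaction lands in $M\otimes P'$, so $P_1$ coacts trivially. The formulas defining $\beta$ identify $(P,Q)$ with $(P',M)$, and under this identification $\beta$ is the edge map from the row $b=0$. Its kernel and cokernel in degrees $i\leq s$ are therefore built from finitely many subquotients of the groups
$$H^a(P';H^b(P_1;\F)\otimes M),\qquad a<s,\quad b\geq1.$$
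Filter $H^b(P_1;\F)$ by weight, so that the quotients are trivial comodules. In weights at most $T$, the displayed group then has dimension at most $O(\log^bT)\cdot\dim H^a(\Omega)_{\leq T}$. It is therefore small.
\end{proof}

Next consider the subcomplex
$$\Omega'=\F[q_0]\cdot\phi(\Omega)=\bigoplus_{r=0}^{p-1}q_0^r\,\phi(\Omega)$$
and the quotient $D=\Omega/\Omega'$. The monomial bases show that $D$ is free over $\F[q_0]$, and that $D/q_0=\overline\Omega/\phi(\overline\Omega)$.

\begin{lem}\label{lem:exponent}
For each $s$, a single power of $q_0$ annihilates $H^s(D)$.
\end{lem}

\begin{proof}
The $P_1$-coaction on $Q$ is $q_m\mapsto q_m\otimes1+q_0\otimes t_m$ for $m\geq1$. So $H^*(P_1;Q)$ is computed by the tensor product over $\F[q_0]$ of the periodic complexes
$$\F[q_0,q_m]\xrightarrow{q_0\partial}\F[q_0,q_m]\xrightarrow{(q_0\partial)^{p-1}}\F[q_0,q_m]\xrightarrow{q_0\partial}\cdots,\qquad \partial=\partial/\partial q_m.$$
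The complex of vector spaces obtained by setting $q_0=1$ is exact in positive degrees and has $H^0=\F[q_m^p]$. A splitting of it decomposes the displayed complex as the sum of $\F[q_0,q_m^p]$, in degree $0$, and a complex on which $q_0^{p-1}$ is $\F[q_0]$-linearly nullhomotopic. Thus $H^0(P_1;Q)=\F[q_0,q_1^p,q_2^p,\ldots]$, and $q_0^{p-1}$ annihilates $H^b(P_1;Q)$ for all $b>0$.

Now take $M=Q$ in \eqref{eq:CE}. The edge map is $H^*(\Omega')\to H^*(\Omega)$, and all other rows are annihilated by $q_0^{p-1}$. In each degree, only finitely many rows contribute to the kernel and cokernel of the edge map. The long exact sequence for $D$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
We show by induction on $s$ that $H^s(\Omega)$ and $H^s(D)$ are small. By Lemma~\ref{lem:beta}, this implies that $H^s(\overline\Omega)$ is small. Assume the claim in degrees less than $s$.

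The kernel of $H^s(\Omega')\to H^s(\Omega)$ is a quotient of $H^{s-1}(D)$, so it is small. Restricting to the summand $r=0$, we find that $\phi=\alpha\beta$ has small kernel on $H^s(\Omega)$. Since $\beta$ has small cokernel, $\alpha$ has small kernel on $H^s(\overline\Omega)$. Since $\beta$ has small kernel, so does $\phi=\beta\alpha$ on $H^s(\overline\Omega)$. The exact sequence
$$H^{s-1}(\overline\Omega)\longrightarrow H^{s-1}(D/q_0)\longrightarrow H^s(\overline\Omega)\xrightarrow{\ \phi\ }H^s(\overline\Omega)$$
now shows that $H^{s-1}(D/q_0)$ is small. Hence $H^{s-1}(D/q_0^c)$ is small for each fixed $c$. By Lemma~\ref{lem:exponent}, one of these groups surjects onto $H^s(D)$, which is therefore small.

Finally, let $a(T)=\dim H^s(\Omega)_{\leq T}$. The exact sequence $H^s(\Omega')\to H^s(\Omega)\to H^s(D)$ gives
$$a(T)\leq p\,a(T/p)+O(T\log^CT).$$
Dividing by $T$ and iterating $O(\log T)$ times yields $a(T)=O(T\log^{C+1}T)$.
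\end{proof}

\section{Moore Objects Modulo a Power of \texorpdfstring{$\tau$}{tau}}\label{sec:moore}

Only finitely many differentials are at issue in Theorem~\ref{thm:E2}, so we work in a category that sees only finitely many. We use the following facts about $BP$-synthetic spectra, from \cite[\S4]{Pstragowski}, \cite[\S9]{BHSBoundaries}, and \cite[Appendix~C]{BHSGalois}.

Synthetic spectra form a stable symmetric monoidal $\infty$-category. It receives a functor $\nu$ from spectra, which preserves those cofiber sequences that are short exact on $BP$-homology. The unit is $\one=\nu\Sph$, and the objects $\nu S^t$ are invertible. Write
$$Y(t)=Y\otimes\nu S^t,\qquad H^{s,t}(Y)=[\one(t),\Sigma^sY].$$
There is a class $\tau\in H^{-1,-1}(\one)$, and the cofibers $\one_h=\one/\tau^h$ form a tower of commutative algebras. Modules over $\one_1$ form Hovey's stable category of $BP_*BP$-comodules, in which maps between suspensions of comodules are Ext groups. The object $\nu X/\tau$ is the comodule $BP_*X$. The $\tau$-Bockstein spectral sequence is multiplicative, and for $\nu X$ it is a reindexing of the Adams--Novikov spectral sequence of $X$.

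Fix $h\geq2$. For a $\one_h$-module $Y$ and $r\leq h$, we write $Y/\tau^r$ for $Y\otimes_{\one_h}\one_r$. The group $H^{s,t}(Y/\tau^r)$ has a filtration by subquotients of the groups $H^{s+i,t+i}(Y/\tau)$, for $0\leq i<r$. There are natural exact sequences
\begin{gather}
H^{s-h,t-h+1}(Y/\tau^{h-1})\longrightarrow H^{s,t}(Y/\tau)\xrightarrow{\ \iota\ }H^{s-h+1,t-h+1}(Y),\label{eq:iota}\\
H^{s,t}(Y)\longrightarrow H^{s,t}(Y/\tau)\xrightarrow{\ \partial\ }H^{s+2,t+1}(Y/\tau^{h-1}),\label{eq:partial}
\end{gather}
where $\iota$ is induced by $\tau^{h-1}$. When $Y=\one_h$, the middle term is the Adams--Novikov $E_2$-page. The kernel of $\iota$ then consists of the classes that have become boundaries after $d_2,\ldots,d_h$. The kernel of $\partial$ consists of the classes on which these differentials vanish.

\begin{dfn}
We define \emph{Moore objects} inductively. A Moore object of length $j$ will be a $\one_h$-module $Y$ with a map $\pi_Y:Y\to\one_h$ and an equivalence $Y/\tau\simeq\Sigma^{-j}N^j[J]$, for an admissible ideal $J$ of length $j$.

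The Moore object of length $0$ is $\one_h$, and those of length $1$ are the fibers of the maps $p^e:\one_h\to\one_h$. Suppose that $Y$ has length $j\geq1$ and ideal $J$, and that $w:Y\to Y(-a|v_j|)$ reduces modulo $\tau$ to multiplication by $v_j^a$, with $a\geq1$. Then the fiber of $w$ is a Moore object of length $j+1$ with ideal $(J,v_j^a)$. It maps to $\one_h$ through $Y$.
\end{dfn}

Modulo $\tau$, the map $\pi_Y$ is, up to sign, the restriction to $N^j[J]$ of the extension class of the chromatic resolution. In particular it induces $\pm\eta$ on $H^{j,*}$.

\begin{lem}\label{lem:nilpotent}
Let $A$ and $A'$ be quotients of $BP_*$ by admissible ideals of length at most $n$. If a homogeneous element $z$ of the ring $H^{0,*}(A'\otimes^{\mathbb L}A)$ maps to zero in $A'\otimes_{BP_*}A$, then $z^{n+1}=0$.
\end{lem}

\begin{proof}
The homology of $A'\otimes^{\mathbb L}A$ is $\mathrm{Tor}_i^{BP_*}(A',A)$, which vanishes unless $0\leq i\leq n$. Multiplication by $z$ is zero on homology, so it carries the $i$-connective cover into the $(i+1)$-connective cover. Its $(n+1)$st power is therefore null.
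\end{proof}

The ring in this lemma acts on $\Ext^{*,*}_{BP_*BP}(A',A)$. Invariants of $A'$ act by precomposition, and invariants of $A$ act by postcomposition.

\begin{prop}\label{prop:selfmap}
Let $Y$ be a Moore object with ideal $J=(p^e,v_1^{i_1},\ldots,v_{j-1}^{i_{j-1}})$, where $1\leq j<n$, and put $B=\max(p^e,i_1,\ldots,i_{j-1})$.
\begin{enumerate}
\item There is a self-map $w$ of $Y$ that reduces to $v_j^a$, with $1\leq a\leq B^{h+n+3}$.
\item If $V$ is a Moore object of length $n$, then $w^c$ annihilates every map $V\to Y$, for an integer $c$ that depends only on $V$ and $h$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $b$ with $B\leq p^b<pB$. Then $v_j^{p^b}$ is invariant modulo $(p,J)$, so $y=v_j^{p^{b+e}}$ is invariant in $A=BP_*/J$. By Lemma~\ref{lem:nilpotent}, the element $z=y\otimes1-1\otimes y$ of $H^{0,*}(A\otimes^{\mathbb L}A)$ satisfies $z^{n+1}=0$. This ring is annihilated by $p^e$. For $q=p^{e+n}$, the coefficients $\binom qi$ with $1\leq i\leq n$ are divisible by $p^e$, and so $y^q\otimes1=1\otimes y^q$. Thus $y^q$ is central in $\Ext^{*,*}_{BP_*BP}(A,A)$.

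The obstruction to lifting a self-map from $Y/\tau^r$ to $Y/\tau^{r+1}$ is a Bockstein. It is a derivation with values in this Ext algebra, which is also annihilated by $p^e$. If a self-map reduces to a power of $y^q$, the Leibniz rule therefore shows that its $p^e$th power lifts. After $h-1$ such steps we obtain $w$, with
$$a=p^{b+e}\cdot p^{e+n}\cdot p^{e(h-1)}\leq B^{h+n+3}.$$

For (2), let $J'$ be the ideal of $V$, let $v_j^i$ be the power of $v_j$ among its generators, and put $A'=BP_*/J'$. Lemma~\ref{lem:nilpotent} applies to $1\otimes v_j^{ai}$. Hence $w^{(n+1)i}$ acts as zero on $\Ext_{BP_*BP}^{*,*}(A',A)$. The bigraded group of maps $V\to Y$ has a filtration of length $h$ by subquotients of this group, so it is annihilated by $w^{h(n+1)i}$.
\end{proof}

We may replace $w$ by a power at each stage. So every admissible ideal contains the ideal of some Moore object of the same length.

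\section{Factorization in Almost All Degrees}\label{sec:count}

We can now show that, in almost all degrees, a class on a Moore object that vanishes in the sphere already vanishes in another Moore object of the same length.

\begin{prop}\label{prop:count}
Let $V$ be a Moore object of length $n\geq1$. Fix $s\in\mathbb Z$ and $1\leq r\leq h$. For each $t\geq0$ outside a thin set, $\pi_V$ factors as
$$V\xrightarrow{\ f\ }Y\xrightarrow{\ \pi_Y\ }\one_h,$$
where $Y$ is a Moore object of length $n$, and $f$ and $\pi_V$ have the same kernel on $H^{s,t}(V/\tau^r)$.
\end{prop}

For the rest of this section, abbreviate $H^{s,t}(Y/\tau^r)$ to $H_r^{s,t}(Y)$. The proof lengthens $Y$ one step at a time, using the following lemma.

\begin{lem}\label{lem:step}
Suppose that $f:V\to Y$ and $w:Y\to Y(-d)$ satisfy $wf=0$. Let $W_m$ be the fiber of $w^m$, and let $G=H_r^{s-1,*}(Y)$. For each $m\geq1$ there is a lift $f':V\to W_m$ of $f$ with the following property. If
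$$(w^{m-1}G/w^mG)_{t+md}=0,$$
then $f$ and $f'$ have the same kernel on $H_r^{s,t}(V)$.
\end{lem}

\begin{proof}
Lift $f$ to $W_1$. The identity of $Y$ and the map $w^{m-1}:Y(-d)\to Y(-md)$ induce a map $W_1\to W_m$, and we let $f'$ be the composite. Suppose that $f(z)=0$. The image of $z$ in $H_r^{s,t}(W_1)$ is then the boundary of some $y\in G_{t+d}$, and $f'(z)$ is the boundary of $w^{m-1}y$. By hypothesis, $w^{m-1}y$ is divisible by $w^m$, so its boundary is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Fix a large $T$, and let $L=p^\ell$ be a parameter to be chosen below. All constants may depend on $V$, $h$, and $s$, but not on $T$ or $L$. Starting from $Y_0=\one_h$ and $f_0=\pi_V$, we construct Moore objects $Y_j$ of length $j$ and lifts $f_j:V\to Y_j$. At each step we discard those $t\in[0,T]$ for which the hypothesis of Lemma~\ref{lem:step} fails.

\medskip
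\noindent\emph{The first step.} A fixed power $w=p^c$ annihilates $f_0$, because a power of $p$ annihilates $V/\tau$.

Recall that $\Ext^{*,2i}(BP_*)$ is annihilated by $\lambda^i-1$ for each $\lambda\in\mathbb Z_{(p)}^\times$. Indeed, the automorphism $[\lambda]$ of a formal group acts naturally on quasi-coherent sheaves on the moduli stack of formal groups, so it commutes with all Ext classes. It acts trivially on $\mathcal O$ and by $\lambda^i$ on $\omega^i$.

Taking $\lambda=1+p^2$, we see that $pL$ annihilates $\Ext^{*,t}(BP_*)$ whenever $L\nmid t$. Hence $(pL)^h$ annihilates $H_r^{s-1,t}(\one_h)$, unless $L$ divides one of $t,\ldots,t+h-1$. Apply Lemma~\ref{lem:step} with $m=1+h(\ell+1)$. This discards $O(T/L)$ values of $t$. The resulting $Y_1$ is the fiber of $p^e$, with $e=cm=O(\log L)$.

\medskip
\noindent\emph{The remaining steps.} Suppose that $Y_j$ and $f_j$ have been constructed, with $1\leq j<n$. Proposition~\ref{prop:selfmap} gives a self-map of $Y_j$. Let $w$ be its $c$th power, with $c$ as in part (2) of that proposition, so that $wf_j=0$. We will take $Y_{j+1}=W_m$ for some $m\leq L$.

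However these integers $m$ are chosen, Proposition~\ref{prop:selfmap} and induction on $j$ bound all the exponents that occur by a fixed power of $L$. So there is a constant $C_0$ such that the degrees of the maps $w^L$, summed over all the steps, total at most $L^{C_0}$. We let $L$ be the largest power of $p$ with $L^{C_0}\leq T$.

It remains to choose $m$. Let $d$ be the degree of $w$, and let $G=H_r^{s-1,*}(Y_j)$. The object $Y_j$ is built from $2^{j-1}$ shifted copies of $Y_1$, and $Y_1/\tau^r$ is built from $re$ shifted copies of $BP_*/p$. The cohomological shifts are bounded by a constant, and the internal shifts are bounded by $T+h$. Since $e=O(\log T)$, Theorem~\ref{thm:size} gives
$$\sum_{t'\leq2T}\operatorname{length}G_{t'}=O(T\log^{C_1}T)$$
for some constant $C_1$. The groups $w^{m-1}G/w^mG$ are successive quotients of one filtration of $G$. So there is an $m\leq L$ for which $w^{m-1}G/w^mG$ is nonzero in at most $O(TL^{-1}\log^{C_1}T)$ degrees $t'\leq2T$. For $t\leq T$ we have $t+md\leq2T$. Lemma~\ref{lem:step}, applied with this $m$, therefore discards at most that many values of $t$.

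\medskip
After $n$ steps, the factorization through $Y_n$ has the required property for every $t\in[0,T]$ that was not discarded. Since $L>T^{1/C_0}/p$, the number of discarded values is $O(T^{1-\delta})$ for any $\delta<1/C_0$. As $T$ was arbitrary, the set of $t$ for which no suitable factorization exists is thin.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Let $E=E_n$ be the Lubin--Tate spectrum of the height $n$ Honda formal group over $\mathbb F_{p^n}$. We first record the sense in which it detects Greek letter elements.

\begin{lem}\label{lem:detect}
Let $J$ be admissible of length $n$, let $x\in\Ext^{0,t}(N^n[J])$ be nonzero, and let $X=BP_*\cdot x$ be the subcomodule that it generates. The extension class $\Sigma^{-n}X\to BP_*$ of the chromatic resolution has nonzero image in $\Ext^n_{BP_*}(X,E_*)$.
\end{lem}

\begin{proof}
By Landweber exactness, the sequences \eqref{eq:chromatic} remain exact after tensoring with $E_*$. For $j<n$, the element $v_j$ is nilpotent on $X$ and invertible on $E_*\otimes v_j^{-1}N^j$, so all Ext groups between these modules vanish. Thus
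$$\Ext^n_{BP_*}(X,E_*)\cong\Hom_{BP_*}(X,E_*\otimes N^n),$$
and our class corresponds, up to sign, to the map $x\mapsto1\otimes x$.

The module $N^n[J]$ has a finite filtration by free modules over the domain $BP_*/I_n$, where $I_n=(v_0,\ldots,v_{n-1})$. Hence $\Ann(x)\subseteq I_n$, and $E_*\otimes X\cong E_*/\Ann(x)E_*$ is nonzero. It is generated by $1\otimes x$, and it injects into $E_*\otimes N^n$ by Landweber exactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E2}(1)]
Take $h=n+1$. Shrinking $J$ enlarges $N^n[J]$, so we may assume that $J$ is the ideal of a Moore object $V$. Regard $x$ as an element of $H^{n,t}(V/\tau)$.

Suppose that $\eta(x)$ is zero or a boundary. A differential into the $n$-line has length at most $n$, so $\pi_V$ annihilates $\iota(x)\in H^{0,t-n}(V)$. For $t$ outside a thin set, Proposition~\ref{prop:count} with $r=h$ and $s=0$ provides a factorization $f:V\to Y$ with $\iota(f(x))=0$.

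Now $Y/\tau$ is the $n$-fold desuspension of a comodule, so $H^{s,*}(Y/\tau)=0$ for $s<n$. The first term of \eqref{eq:iota} therefore vanishes for $s=n$, and we conclude that $f(x)=0$. Modulo $\tau$, the map $f$ is a shifted map of comodules, so it vanishes on $\Sigma^{-n}(BP_*\cdot x)$. The same is then true of $\pi_V=\pi_Yf$, contradicting Lemma~\ref{lem:detect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $BP_*V=BP_*/(v_0^{i_0},\ldots,v_{n-1}^{i_{n-1}})$, and suppose that $f$ induces $v_n^i$. The cofiber sequences that build $V$ are short exact on $BP$-homology. By the geometric boundary theorem \cite[2.3.4]{RavenelGreen}, our composite has filtration at least $n$, and is represented on the $n$-line by
$$\pm\eta\bigl(v_n^{ik}/v_0^{i_0}\cdots v_{n-1}^{i_{n-1}}\bigr).$$
The degree of this class is a nonconstant affine function of $k$. By Theorem~\ref{thm:E2}(1), it is nonzero on the $E_\infty$-page for $k$ outside a thin set.

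The composite vanishes in $\pi_*L_{n-1}\Sph$ because $L_{n-1}V=0$. To treat $L_n$, let $C_j$ be the fiber of $\Sph\to L_j\Sph$, and let $C_{-1}=\Sph$. By the localization theorem \cite[Chapters~7--8]{RavenelOrange}, the maps $C_j\to C_{j-1}$ are, up to suspension, the boundary maps of cofiber sequences realizing \eqref{eq:chromatic}. Each of them raises Adams--Novikov filtration, again by the geometric boundary theorem. So every element in the image of $\p_{}$\unskip$\pi_*C_n\to\pi_*\Sph$ has filtration at least $n+1$. Our element has filtration exactly $n$, and is therefore nonzero in $\pi_*L_n\Sph$.
\end{proof}

The stems $kb-d$ form an arithmetic progression, so Corollary~\ref{cor:layers} follows.

\section{Real Orientations and Proof of Theorem~\ref{thm:diff}}\label{sec:real}

From now on $p=2$. Let $C_2$ act on $E$ by the formal inverse, and regard $E$ as a cofree genuine $C_2$-spectrum. Write $\sigma$ for the sign representation and $\rho=1+\sigma$.

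\subsection{Gap and Periodicity for Quotients of $E$}

\begin{dfn}[\cite{HillMeier}]
A $C_2$-spectrum $X$ is \emph{strongly even} if, for every $q\in\mathbb Z$, we have $\pi^e_{2q-1}X=\pi^{C_2}_{q\rho-1}X=0$, and restriction $\pi^{C_2}_{q\rho}X\to\pi^e_{2q}X$ is bijective.
\end{dfn}

Hahn and Shi use their Real orientation to transport the differentials of Hu and Kriz \cite{HuKriz} from $MU_{\mathbb R}$ to $E$. We need the following part of their conclusion.

\begin{thm}[{\cite[Theorem~1.2 and \S6]{HahnShi}}]\label{thm:HS}
The $C_2$-spectrum $E$ is strongly even. In its $RO(C_2)$-graded homotopy fixed point spectral sequence, the invertible classes $\bar u$ and $u_{2\sigma}^{2^n}$ are permanent cycles, where $|\bar u|=\rho$ and $|u_{2\sigma}|=2-2\sigma$. There is a differential
$$d_{2^{n+1}-1}\bigl(u_{2\sigma}^{2^{n-1}}\bigr)=\bar u^{2^n-1}a_\sigma^{2^{n+1}-1}.$$
\end{thm}

In particular, the regular sequence $u_0=2,u_1,\ldots,u_{n-1}$ that generates the maximal ideal of $E_0$ lifts to classes $\bar u_j\in\pi_0E^{hC_2}$. For positive integers $a_j$, we can therefore form the equivariant $E$-modules
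$$M_j=E/(\bar u_0^{a_0},\ldots,\bar u_{j-1}^{a_{j-1}}),\qquad0\leq j\leq n.$$

\begin{prop}\label{prop:gap}
Let $t\equiv-2\pmod{2^{n+2}}$. In the homotopy fixed point spectral sequence of $M_n$, every nonzero class in $H^0(C_2;\pi_tM_n)$ supports a differential of length at most $2^{n+1}-1$.
\end{prop}

\begin{proof}
We begin with the gap argument of \cite{HHR}. Suppose that $X$ is strongly even. Its odd slices vanish, and its $2m$-slice is $\Sigma^{m\rho}H\underline A$ with $A=\pi^e_{2m}X$ \cite{HillMeier}. The group $\pi_{-2}^{C_2}$ of this slice is zero for $m\geq0$ by connectivity. For $m=-i<0$ it is
$$\widetilde H^2(S^{i\rho}/C_2;A)=\widetilde H^2(\Sigma^{i+1}\mathbb{RP}^{i-1};A)=0.$$
So $\pi_{-2}^{C_2}X=0$. Applying this to $\Sigma^{-q\rho}X$ gives $\pi^{C_2}_{q\rho-2}X=0$ for all $q$.

It now follows from the long exact sequence that the cofiber of a self-map of $X$ is strongly even, provided the map is injective on $\pi_*^eX$. Thus each $M_j$ is strongly even. It is also cofree, so $\pi_{-2}M_n^{hC_2}=0$. The permanent cycle $\bar u^{2^{n+1}}u_{2\sigma}^{2^n}$ detects a unit in $\pi_{2^{n+2}}E^{hC_2}$, and therefore $\pi_tM_n^{hC_2}=0$.

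The differential in Theorem~\ref{thm:HS} hits a unit in the Tate spectral sequence of $E$. The Tate spectral sequence of $M_n$ is a module over this one, so it vanishes on the $E_{2^{n+1}}$-page. On that page it agrees with the homotopy fixed point spectral sequence in filtrations at least $2^{n+1}$. The latter spectral sequence thus has no further differentials, and it converges strongly. Since $\pi_tM_n^{hC_2}=0$, no nonzero class in $H^0(C_2;\pi_tM_n)$ reaches that page.
\end{proof}

\subsection{Differentials on Greek Letter Elements}

For an $E$-module $M$, the comodule $BP_*M$ is extended from $\pi_*M$. Its Adams--Novikov spectral sequence is therefore concentrated on the $0$-line, and the filtered spectrum underlying $\nu M$ is naturally the Whitehead tower of $M$. Put $\mathcal M_j=\nu M_j/\tau^h$, a $\one_h$-module with $C_2$-action. Then
\begin{equation}\label{eq:postnikov}
H^{0,t}(\mathcal M_j^{hC_2})\cong\pi_t\bigl(M_j[t,t+h-1]\bigr)^{hC_2},
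\end{equation}
where the brackets denote a Postnikov section. The sequence $u_0,\ldots,u_{n-1}$ is regular on the free $E_*$-module $BP_*E$. So $\mathcal M_{j+1}$ is the cofiber of $\bar u_j^{a_j}$ on $\mathcal M_j$, and we have boundary maps $\Sigma^{-j-1}\mathcal M_{j+1}\to\Sigma^{-j}\mathcal M_j$.

\begin{lem}\label{lem:lift}
Let $Y$ be a Moore object of length $n$. For suitable exponents $a_j$, the composite $Y\to\one_h\to\mathcal M_0^{hC_2}$ lifts to a map $g:Y\to\Sigma^{-n}\mathcal M_n^{hC_2}$.
\end{lem}

\begin{proof}
Let $J'$ be the ideal of $Y$, and suppose that we have a lift to $\Sigma^{-j}\mathcal M_j^{hC_2}$. Filter first by powers of $\tau$, and then by the homotopy fixed point filtration. The group of maps $Y\to\Sigma^{-j}\mathcal M_j^{hC_2}$ then has a finite filtration by subquotients of the groups
$$H^a\bigl(C_2;\Ext^b_{BP_*}(BP_*/J',\pi_*M_j)\bigr).$$
These Ext groups are annihilated by $J'E_*$, which contains a power of $u_j$. So some power $\bar u_j^{a_j}$ annihilates our lift, which therefore lifts one step further.
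\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E2}(2)]
Take $h=2^{n+1}-1$. As before, we may assume that $J$ is the ideal of a Moore object $V$, and regard $x$ as an element of $H^{n,t}(V/\tau)$.

Suppose that $d_2,\ldots,d_h$ all vanish on $\eta(x)$. Then $\pi_V$ annihilates the class $\partial x\in H^{n+2,t+1}(V/\tau^{h-1})$. For $t$ outside a thin set, Proposition~\ref{prop:count} with $r=h-1$ and $s=n+2$ provides a factorization $f:V\to Y$ with $\partial f(x)=0$. By \eqref{eq:partial}, the class $f(x)$ lifts to $H^{n,t}(Y)$.

Choose $g$ as in Lemma~\ref{lem:lift}. The class $gf(x)\in H^0(C_2;\pi_tM_n)$ then lifts to the group \eqref{eq:postnikov}. It therefore supports no differential of length at most $h$, and by Proposition~\ref{prop:gap} it is zero.

Now forget the action and reduce modulo $\tau$. The map $gf$ becomes a shift of a comodule map $N^n[J]\to BP_*M_n$, and we have shown that this map vanishes on $X=BP_*\cdot x$. The composite
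$$\Sigma^{-n}X\longrightarrow BP_*\longrightarrow BP_*E$$
factors through it, and so is null. Under the isomorphism $\Ext^n_{BP_*BP}(X,BP_*E)\cong\Ext^n_{BP_*}(X,E_*)$, this contradicts Lemma~\ref{lem:detect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Take $J=(2,v_1,\ldots,v_{n-1})$ and $x=v_n^k/2v_1\cdots v_{n-1}$. The degree $t$ of $x$ satisfies
$$t/2=k(2^n-1)-(2^n-n-1).$$
Since $(2^n-1)^2\equiv1\pmod{2^{n+1}}$, the condition $t\equiv-2\pmod{2^{n+2}}$ is equivalent to
$$k\equiv(2^n-1)(2^n-n-2)\equiv n+2+2^n(n-1)\pmod{2^{n+1}}.$$
The theorem now follows from Theorem~\ref{thm:E2}(2).
\end{proof}

\end{document}
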